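# Exact constraints on the functional renormalization group for the random field Ising model: Ground-state dominance and breakdown of dimensional reduction in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cumulants of the renormalized disorder of the random field Ising model directly in the ground state. We first show that on a finite lattice they obey the "ultralocal" flow equations of Tissier and Tarjus [Phys. Rev. B **85**, 104202 (2012)], with no hypothesis on the non-ultralocal terms. We then bound the second cumulant from above, uniformly in the system size. This leads to the rigorous exponent inequality $(d-4+\bar\eta)(2\delta+1)\ge 2d$, which the dimensional-reduction exponents violate in $d=4$. Dimensional reduction therefore fails in four dimensions, and it cannot be restored by tuning the ferromagnetic couplings or the distribution of the random field.

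## I. INTRODUCTION

Perturbation theory predicts that the random field Ising model (RFIM) [1] in $d$ dimensions has the critical exponents of the pure model in $d-2$ [2]. Parisi and Sourlas traced this "dimensional reduction" to a supersymmetry of the zero-temperature stochastic field equation [3]. The prediction was disproved in $d=3$, where the model orders although the pure chain does not [4]. No such argument is available in $d=4$, where both models have a transition. There, the evidence against dimensional reduction comes from simulations [5] and approximate renormalization-group calculations. Simulations in $d=5$ are compatible with it [6].

Tissier and Tarjus [7] addressed the problem through a nonperturbative functional renormalization group (NP-FRG) in a superfield formalism. They introduced several copies of the system, weighted the solutions of the field equation with an auxiliary temperature $\beta^{-1}$, and derived exact RG equations (ERGE's) for the cumulants of the renormalized disorder. Their main conclusion is that the ground state is described by the simpler "ultralocal" hierarchy reached when $\beta\to\infty$. It rests on the hypothesis that the non-ultralocal terms stay bounded. Moreover, the hierarchy is not closed, and information on supersymmetry has been extracted from it only after truncation.

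In the truncated equations, the supersymmetric fixed point disappears below $d\approx5.1$ [8,9]. Kaviraj, Rychkov, and Trevisani instead argue that it only becomes unstable, and that it should be reachable in $d=4$ by tuning the distribution of the random field [10]. The known bounds on the temperature exponent $\theta$ [11,12],

$$\frac d2-d_\phi\le\theta\le\frac d2,\tag{1}$$

where $d_\phi=(d-4+\bar\eta)/2$ is the dimension of the field, do not decide the issue. They allow the supersymmetric value $\theta=2$ in $d=4$.

Our starting point is that the ground state is an absolute minimum of the action. This has two consequences.

(1) Its energy is a convex function of the sources, even across avalanches. This is enough to prove the ultralocal hierarchy without the hypothesis made in Ref. [7].

(2) The ground states of two copies with ordered sources are themselves ordered, and they differ at each site by a bounded amount. This gives a closed inequality between the first two cumulants, with no truncation.

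From the second property we derive our main result,

$$d_\phi\ge\frac{d}{2\delta+1},\tag{2}$$

where $\delta$ is the exponent of the critical isotherm. No scaling hypothesis is used. Dimensional reduction in $d=4$ would require $1/8\ge4/31$, which is false. With the usual scaling relations, Eq. (2) lowers the upper bound in Eq. (1) to $(d-d_\phi)/2$. To our knowledge, neither Eq. (2) nor a proof of the failure of dimensional reduction in $d=4$ has been given before.

Several ingredients are borrowed. Equation (2) is a random-field counterpart of the Buckingham–Gunton inequality [13]. Aizenman, Wehr, and Peled related the random-field derivative of an energy difference to the disagreement between two states, and used it to bound fluctuations from below [14]. Chatterjee combined monotonicity with Gaussian variance estimates to exclude replica symmetry breaking [15]. The description of the FRG by a Burgers equation for the ground state is due to Balents, Bouchaud, and Mézard, and to Le Doussal [16].

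The article is organized as follows. Section II introduces the model and the exponents. In Sec. III we prove the ERGE's for the ground state. The bounds on the second cumulant are derived in Sec. IV and applied to dimensional reduction in Sec. V. We conclude in Sec. VI. Two appendices extend the proofs to other microscopic models.

## II. THE GROUND-STATE FORMALISM FOR THE RFIM

### A. Model and generating functionals

We work on a periodic hypercubic lattice $\Lambda$ with $N=L^d$ sites and write $f\cdot g=\sum_xf_xg_x$. At the running scale $k$ the action is

$$S_k[\varphi]=\frac12\varphi\cdot A_k\varphi+\sum_xU_B(\varphi_x),\qquad A_k=-\nabla^2+\widehat R_k,\tag{3}$$

with $U_B(\varphi)=(\tau/2)\varphi^2+(u/4!)\varphi^4$, $u>0$, and $\tau$ of either sign. The random field $h$ is a centered Gaussian with covariance $C_k=\Delta_B-\widetilde R_k$. An overline denotes the average over $h$.

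The cutoff functions $\widehat R_k$ and $\widetilde R_k$ play the same role as in Ref. [7]. We take them real, symmetric, translation invariant, positive semidefinite, and continuously differentiable in $t=\log k$, with $C_k$ positive definite. The original model has $\widehat R=\widetilde R=0$, and for it we drop the index $k$.

The random generating functional is $w_k[h+J]$, where

$$w_k[g]=\max_\varphi\,\{g\cdot\varphi-S_k[\varphi]\}.\tag{4}$$

Because of the quartic term, maximizers exist and are bounded by a constant times $1+|g|$, locally uniformly in $t$. Hence $w_k[g]$ is locally Lipschitz in $(t,g)$, with a constant that grows polynomially in $g$.

The function $w_k$ is convex, so it is differentiable for almost every $g$. Every maximizer is a subgradient. The ground state $\varphi_k[g]$ is therefore unique for almost every $g$. Where it is unique, the maximizers at neighboring $(t,g)$ converge to it by compactness. Using each maximizer as a trial configuration for the other problem then gives

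$$\frac{\partial w_k}{\partial g_x}=\varphi_{k,x}[g],\qquad \partial_tw_k=-\frac12\,\varphi_k[g]\cdot\partial_t\widehat R_k\,\varphi_k[g].\tag{5}$$

For fixed $k$ and $J$, these relations hold at $g=h+J$ with probability one.

Let $W_{kp}[J_1,\dots,J_p]$ be the joint cumulant of the $w_k[h+J_a]$, $a=1,\dots,p$. The first cumulant is the Gaussian smoothing of a convex function with superlinear growth. It is thus smooth, its Hessian is positive definite, and the relation $\phi=W_{k1}^{(1)}[J]$ can be inverted to give $J[\phi]$. The first two cumulants associated with the effective average action are

$$\begin{aligned}\Gamma_{k1}[\phi]&=-W_{k1}[J[\phi]]+J[\phi]\cdot\phi-\tfrac12\phi\cdot\widehat R_k\phi,\\ \Gamma_{k2}[\phi_1,\phi_2]&=W_{k2}[J[\phi_1],J[\phi_2]]+\phi_1\cdot\widetilde R_k\phi_2.\end{aligned}\tag{6}$$

### B. Critical exponents, supersymmetry, and dimensional reduction

For the original model, a uniform source $J$, and a set $B$ of $|B|$ sites, define

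$$m_L(J)=\overline{\varphi_x[h+J]},\qquad Q_L(B)=\frac1{|B|^2}\sum_{x,y\in B}\overline{\varphi_x[h]\,\varphi_y[h]}.\tag{7}$$

The first quantity is the magnetization. The second is the block average of the disconnected correlation function at zero source.

Let $m(J)$ and $Q(\ell)$ be their upper limits when $L\to\infty$, with $B$ a fixed cube of side $\ell$. At a critical point, $\delta$ and $\bar\eta$ are defined by

$$m(J)=J^{1/\delta+o(1)},\qquad Q(\ell)=\ell^{-2d_\phi+o(1)},\qquad 2d_\phi=d-4+\bar\eta,\tag{8}$$

for $J\to0^+$ and $\ell\to\infty$. Scaling near a zero-temperature fixed point [12] relates them to $\theta$ and to the anomalous dimension $\eta$ of the connected function:

$$\theta=2+\eta-\bar\eta,\qquad(\delta+1)\,d_\phi=d-\theta.\tag{9}$$

We use Eq. (9) only to translate our results.

Invariance under superrotations implies the Ward–Takahashi identity [7]

$$\Gamma_2^{(11)}(q^2;\phi,\phi)=\Delta_B\,\partial_{q^2}\Gamma_1^{(2)}(q^2;\phi).\tag{10}$$

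At a fixed point this gives $\bar\eta=\eta$ and $\theta=2$. In $d=4$, dimensional reduction predicts the exponents of the planar Ising model [17]:

$$\bar\eta=\eta=\tfrac14,\qquad d_\phi=\tfrac18,\qquad\delta=15.\tag{11}$$

## III. GROUND-STATE FLOW WITHOUT THE HYPOTHESIS OF "GRASSMANNIAN ULTRALOCALITY"

### A. ERGE for the cumulants

Let $P=\{1,\dots,p\}$ and $w_a=w_k[h+J_a]$. For a set $I$ of copies, let $W_I$ be the joint cumulant of the $w_a$ with $a\in I$, and let $W_\emptyset=0$. We write $\partial_{ax}=\partial/\partial J_{a,x}$ and $\mathcal D_x=\sum_{a\in P}\partial_{ax}$, and we denote by $a'$ an additional copy.

*For every $p$ and all sources, coinciding or not, the ground-state cumulants satisfy*

$$\begin{aligned}\partial_tW_P=&-\frac12\sum_{x,y}\partial_t\widehat R_{k,xy}\sum_{a\in P}\Big\{\partial_{ax}\partial_{a'y}W_{P\cup a'}\Big|_{J_{a'}=J_a}+\sum_{I\sqcup I'=P\setminus a}\partial_{ax}W_{I\cup a}\,\partial_{ay}W_{I'\cup a}\Big\}\\&-\frac12\sum_{x,y}\partial_t\widetilde R_{k,xy}\Big\{\mathcal D_x\mathcal D_yW_P+\sum_{I\sqcup I'=P}\mathcal D_xW_I\,\mathcal D_yW_{I'}\Big\},\end{aligned}\tag{12}$$

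*and all the derivatives that appear exist and are continuous.* The inner sums run over ordered pairs of disjoint, possibly empty, sets.

Equation (12) is the ultralocal hierarchy of Ref. [7] before the Legendre transform. The general flow equation also contains a term in which $\partial_t\widehat R_k$ is contracted with two derivatives acting on the same argument of one cumulant. Ultralocality removes this term because a Grassmann delta function vanishes at coinciding points. In Eq. (12) it is absent from the start.

The equations for the $\Gamma_{kp}$ follow by the chain rule, wherever the additional derivatives that they contain exist. For $p=1$ no additional derivative is needed, and Eq. (6) gives

$$\partial_t\Gamma_{k1}=\frac12\mathrm{Tr}\big[\partial_t\widehat R_k\,\widetilde P_k+\partial_t\widetilde R_k\,\widehat P_k\big],\tag{13}$$

with $\widehat P_k=W_{k1}^{(2)}$ and $\widetilde P_k=W_{k2}^{(11)}[J,J]=\widehat P_k(\Gamma_{k2}^{(11)}-\widetilde R_k)\widehat P_k$. This is the first ultralocal equation of Ref. [7].

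### B. Derivation

Consider a moment $\overline{\prod_aw_a}$. By Sec. II A and dominated convergence, each factor can be differentiated once under the average, with respect to its own source or to $t$. The result is continuous, because each ground state is almost surely continuous at any given value of the parameters.

The operator $\mathcal D_x$ shifts all sources together. A change of integration variable transfers it to the Gaussian density, so it can be applied any number of times. This proves the regularity statement. In particular, we never differentiate a ground state, which jumps at avalanches.

The scale enters through $C_k$ and through the $w_a$, and we add the two contributions. For the first, introduce commuting variables with $\lambda_a^2=0$. The relation between moments and cumulants reads

$$\mathcal Z\equiv\overline{\prod_{a\in P}(1+\lambda_aw_a)}=\exp\Big(\sum_{I\subset P}W_I\prod_{a\in I}\lambda_a\Big).\tag{14}$$

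The heat equation for the Gaussian density contributes $-\frac12\sum_{x,y}\partial_t\widetilde R_{k,xy}\mathcal D_x\mathcal D_y\mathcal Z$ to $\partial_t\mathcal Z$. Dividing by $\mathcal Z$ and extracting the coefficient of $\lambda_1\cdots\lambda_p$ gives the second line of Eq. (12).

For the second contribution, we use the multilinearity of joint cumulants, denoted $\kappa$. By Eq. (5), each $w_a$ is replaced in turn by $-\frac12\sum_{x,y}\partial_t\widehat R_{k,xy}XX'$, with $X=\partial_{ax}w_a$ and $X'=\partial_{ay}w_a$. The formula for a cumulant containing a product [18] is

$$\kappa(XX',w_{P\setminus a})=\kappa(X,X',w_{P\setminus a})+\sum_{I\sqcup I'=P\setminus a}\kappa(X,w_I)\,\kappa(X',w_{I'}),\tag{15}$$

where $w_I$ stands for the list of the $w_b$ with $b\in I$. These are the terms in the first line of Eq. (12), which completes the proof.

## IV. EXACT BOUNDS ON THE SECOND CUMULANT OF THE RENORMALIZED DISORDER

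### A. Comparing the ground states of two copies

We call the regulator "ferromagnetic" if $A_{k,xy}\le0$ for $x\ne y$. This covers the original model. It also covers the mass regulator $\widehat R_k=k^2$, $\widetilde R_k=0$, which satisfies the supersymmetry condition $\widetilde R_k=-\Delta_B\partial_{q^2}\widehat R_k$ of Ref. [7].

Let $K$ be the positive root of $\tau K+uK^3/24=1$. It depends neither on $L$ nor on $k$.

*Let the regulator be ferromagnetic, let $0\le f_x\le1$ for all $x$, and suppose that the ground states at $g$ and $g+f$ are unique. Then*

$$0\le D_x\le K,\qquad D\equiv\varphi_k[g+f]-\varphi_k[g].\tag{16}$$

The lower bound is the standard monotonicity property [19]. To prove it, write $\varphi=\varphi_k[g]$ and $\varphi'=\varphi_k[g+f]$, and let $\varphi^\wedge$ and $\varphi^\vee$ be their sitewise minimum and maximum. For any two sites,

$$\varphi^\wedge_x\varphi^\wedge_y+\varphi^\vee_x\varphi^\vee_y\ge\varphi_x\varphi_y+\varphi'_x\varphi'_y.$$

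The sum of the single-site terms is the same for both pairs of configurations. Hence $S_k[\varphi^\wedge]+S_k[\varphi^\vee]\le S_k[\varphi]+S_k[\varphi']$. Since $f\ge0$, we also have

$$g\cdot\varphi^\wedge+(g+f)\cdot\varphi^\vee\ge g\cdot\varphi+(g+f)\cdot\varphi'.$$

The configurations $\varphi^\wedge$ and $\varphi^\vee$ must then be maximizers at $g$ and $g+f$, respectively. Uniqueness gives $\varphi^\wedge=\varphi$, that is, $D\ge0$.

For the upper bound, subtract the two field equations:

$$(A_kD)_x+U_B'(\varphi_x+D_x)-U_B'(\varphi_x)=f_x.\tag{17}$$

At a site where $D_x$ is maximal,

$$(A_kD)_x=\sum_{y\ne x}A_{k,xy}(D_y-D_x)+\widehat R_k(q=0)\,D_x\ge0.$$

In addition, $(\varphi_x+D_x)^3-\varphi_x^3\ge D_x^3/4$. Equation (17) then gives $\tau D_x+uD_x^3/24\le1$, so that $D_x\le K$.

Below we use Eq. (16) in the form $D_x^2\le KD_x$, which holds whatever the spatial extent of the avalanches. After averaging, it bounds a two-copy quantity by a difference of one-copy quantities.

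### B. Bounds along the flow

For uniform fields, set $V_k=\Gamma_{k2}/N$ and

$$\mathcal V_k(\phi_1,\phi_2)=V_k(\phi_1,\phi_1)+V_k(\phi_2,\phi_2)-2V_k(\phi_1,\phi_2).\tag{18}$$

This is the integral over the square $[\phi_1,\phi_2]^2$ of $V_k^{(11)}$, the second cumulant of the renormalized random field at zero momentum.

*For a ferromagnetic regulator, any $L$ and $k$, and uniform fields whose sources differ by at most $1$,*

$$\Delta_B(\phi_2-\phi_1)^2\le\mathcal V_k(\phi_1,\phi_2)\le K\Delta_B\,|\phi_2-\phi_1|.\tag{19}$$

We use two facts about a locally Lipschitz function $Y(h)$ whose gradient grows at most polynomially:

$$\overline{\nabla Y}\cdot C_k\overline{\nabla Y}\le\mathrm{Var}\,Y\le\overline{\nabla Y\cdot C_k\nabla Y}.\tag{20}$$

By Gaussian integration by parts, the left-hand side is the variance of the orthogonal projection of $Y$ on the linear functions of $h$, which proves the first inequality. The second is the Gaussian Poincaré inequality [20].

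Take $\phi_1<\phi_2$, with uniform sources $J_1<J_2$, and let $Y=w_k[h+J_2]-w_k[h+J_1]$. Its gradient is the difference $D$ of the two ground states, and $\overline{D_x}=\phi_2-\phi_1$. From Eq. (6),

$$N\mathcal V_k=\mathrm{Var}\,Y+\overline D\cdot\widetilde R_k\overline D.$$

Since $C_k+\widetilde R_k=\Delta_B$, the lower bound in Eq. (19) follows from Eq. (20). For the upper bound, the positivity of $\widetilde R_k$ gives $\overline D\cdot\widetilde R_k\overline D\le\overline{D\cdot\widetilde R_kD}$. Therefore

$$N\mathcal V_k\le\Delta_B\sum_x\overline{D_x^2}\le K\Delta_B\sum_x\overline{D_x}=NK\Delta_B(\phi_2-\phi_1),$$

which proves Eq. (19).

The lower bound is a two-source version of the Schwartz–Soffer inequality [11]. The upper bound limits the growth of the renormalized disorder. If the flow reaches a zero-temperature fixed point, $\mathcal V_k$ is of order $k^{d-2\theta}$ for $\phi_2-\phi_1$ of order $k^{d_\phi}$. Equation (19) then requires

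$$d_\phi\le d-2\theta\le2d_\phi.\tag{21}$$

### C. From distinct sources to equal sources

Equation (21) assumes scaling and a special regulator. We now remove both assumptions by bounding the correlation function of the original model at zero source.

*For any $L$, any nonempty $B\subset\Lambda$, and any $0<J\le1$,*

$$Q_L(B)\le2\,m_L(J)^2+\frac{8K\Delta_B\,m_L(J)}{|B|\,J^2}.\tag{22}$$

We compare two copies whose sources differ only in $B$. At criticality the response to this difference extends far outside $B$, and its sum over the lattice need not stay bounded when $L\to\infty$. We control it by adding a uniform background source $s$ to both copies and averaging over $s$.

Set $j=J/2$. Let $b$ be the source equal to $j$ in $B$ and to $0$ elsewhere, and let $M=\sum_{x\in B}\varphi_x[h]$. For $0\le s\le j$, define

$$Y_s=w[h+s+b]-w[h+s],\qquad y(s)=\overline{Y_s}.\tag{23}$$

By convexity, $Y_s$ lies between $b\cdot\varphi[h+s]$ and $b\cdot\varphi[h+s+b]$. Since $s\ge0$ and $s+b_x\le J$, the ordering of the ground states gives, almost surely,

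$$jM\le Y_s\le b\cdot\varphi[h+J].\tag{24}$$

The law of $M$ is symmetric, because $\varphi[-h]=-\varphi[h]$. Averaging Eq. (24) thus gives

$$0\le y(s)\le j|B|\,m_L(J).\tag{25}$$

Next, $\nabla Y_s=D=\varphi[h+s+b]-\varphi[h+s]$. A change of $s$ is a uniform shift of $h$, so $y'(s)=\sum_x\overline{D_x}$. Equations (16) and (20) then give

$$\mathrm{Var}\,Y_s\le\Delta_B\sum_{x\in\Lambda}\overline{D_x^2}\le K\Delta_B\,y'(s).\tag{26}$$

Let $M_+=\max(M,0)$. By symmetry and Eqs. (24) and (26),

$$\tfrac12j^2\,\overline{M^2}=j^2\,\overline{M_+^2}\le\overline{Y_s^2}\le y(s)^2+K\Delta_B\,y'(s).$$

The left-hand side does not depend on $s$. We average over $s\in[0,j]$, which turns $y'(s)$ into $[y(j)-y(0)]/j$, and use Eq. (25):

$$\tfrac12j^2\,\overline{M^2}\le j^2|B|^2m_L(J)^2+K\Delta_B|B|\,m_L(J).$$

Since $Q_L(B)=\overline{M^2}/|B|^2$ and $j=J/2$, this is Eq. (22).

## V. BREAKDOWN OF DIMENSIONAL REDUCTION

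### A. The exponent inequality

The constants in Eq. (22) do not depend on $L$, so we can let $L\to\infty$ at fixed $B$ and $J$. Suppose that $m(J)\le aJ^{1/\delta}$ for small $J$. For a cube of side $\ell$, choose $J=\ell^{-d\delta/(2\delta+1)}$. The two terms in Eq. (22) are then bounded by the same power of $\ell$, and for large $\ell$,

$$Q(\ell)\le(2a^2+8K\Delta_Ba)\,\ell^{-2d/(2\delta+1)}.\tag{27}$$

If only the weaker behavior in Eq. (8) is known, we apply Eq. (27) with any $\delta'>\delta$ and let $\delta'$ decrease to $\delta$. *Whenever the exponents in Eq. (8) exist, they satisfy*

$$(d-4+\bar\eta)(2\delta+1)\ge2d.\tag{28}$$

This is Eq. (2).

### B. Four dimensions

With the values in Eq. (11), the left-hand side of Eq. (28) is $31/4$ and the right-hand side is $8$. Therefore:

*There are no values of $\tau$, $u$, and $\Delta_B$ for which the four-dimensional RFIM has both $\delta=15$ and $\bar\eta=1/4$.*

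Indeed, $\delta=15$ forces $\bar\eta\ge8/31$, and $\bar\eta=1/4$ forces $\delta\ge31/2$. The conclusion that dimensional reduction fails is unconditional, since the existence of the exponents is part of the prediction being refuted. Logarithmic corrections are allowed by Eq. (8) and do not affect it.

With the scaling relations (9), Eq. (28) takes the equivalent forms

$$\theta\le\frac{d-d_\phi}2,\qquad2\eta-\bar\eta\le d_\phi,\qquad3\bar\eta\ge4\eta+4-d.\tag{29}$$

These agree with Eq. (21), and they halve the interval allowed by Eq. (1). The value $\theta=2$ requires $d\ge4+d_\phi$. In $d=4$ this excludes every supersymmetric scaling behavior with $d_\phi>0$, including multicritical ones.

The table compares the second form with published simulations and with dimensional reduction.

| Exponents | $2\eta-\bar\eta$ | $d_\phi$ | Eq. (29) |
|---|---|---|---|
| $d=3$, simulation [21] | 0.0026(10) | 0.014 | satisfied |
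| $d=4$, simulation [5] | 0.0322(24) | 0.177 | satisfied |
| $d=4$, dimensional reduction | 1/4 | 1/8 | violated |
| $d=5$, dimensional reduction | 0.036 | 0.518 | satisfied |

### C. Connected and disconnected susceptibilities

There is also a finite-size version that involves no exponent. Let $\bar\chi_L=NQ_L(\Lambda)$ be the disconnected susceptibility. Let $\chi_L=\max_{0\le J\le1}m_L'(J)$ be the peak value of the averaged connected susceptibility, so that $m_L(J)\le\chi_LJ$.

In Eq. (22), take $B=\Lambda$ and $J^3=2K\Delta_B/(N\chi_L)$, which is allowed when $N\chi_L\ge2K\Delta_B$. The right-hand side is then at most $6\chi_L^2J^2$, and

$$\bar\chi_L^{\,3}\le864\,(K\Delta_B)^2L^d\,\chi_L^4.\tag{30}$$

Inserting $\bar\chi_L\sim L^{4-\bar\eta}$ and $\chi_L\sim L^{2-\eta}$ gives the last form of Eq. (29) again. Multiplying Eq. (30) by $\bar\chi_L$ and taking the fourth root gives

$$\frac{\bar\chi_L}{\chi_L}\le6\sqrt{K\Delta_B}\;L^{d/2}\,Q_L(\Lambda)^{1/4}.\tag{31}$$

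Supersymmetric scaling predicts that this ratio is of order $L^2$. In $d=4$, Eq. (31) shows that it is $o(L^2)$ whenever the mean-square magnetization $Q_L(\Lambda)$ tends to zero, however slowly.

### D. Can dimensional reduction be restored by fine-tuning?

The proof of Eq. (22) uses only convexity, translation invariance, the $Z_2$ symmetry, Eq. (16), and the Poincaré inequality. Appendix A proves Eq. (16) for Ising spins and for even polynomial potentials, with any translation-invariant ferromagnetic pair couplings and at any temperature.

Now let the $h_x$ be independent, with a common symmetric density that satisfies $\mathrm{Var}\,F\le c\,\overline{F'^2}$ for all locally Lipschitz $F$. The product measure obeys the Poincaré inequality with the same constant [20]. Equation (22) then holds with $c$ in place of $\Delta_B$. This class includes the two-sided exponential distribution and the convolution of any bounded symmetric distribution with a Gaussian of nonzero width [22]. In particular, it includes the double Gaussians that interpolate toward the bimodal distribution.

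Appendix B treats all symmetric distributions with an exponential moment, including discrete ones. In that case $\delta$ refers to a uniform source combined with a bias of the same order in the distribution. Both perturbations are odd under $Z_2$, and dimensional reduction again predicts $\delta=15$.

The exponents in Eq. (11) are thus excluded in all of these four-dimensional models. Within this class, the tuning proposed in Ref. [10] cannot produce them, whatever the number of parameters adjusted.

## VI. CONCLUSION

We have strengthened the description of ground-state dominance in Ref. [7] in two ways. First, the ultralocal hierarchy holds exactly for the ground-state cumulants on a finite lattice, without a hypothesis on non-ultralocal terms. Second, these cumulants obey closed bounds that are uniform in the system size. The bounds give Eq. (28) and prove that dimensional reduction fails in $d=4$, which confirms one prediction of the truncated NP-FRG [8,9].

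Some questions remain open. We have bypassed the weighted functional of Ref. [7] and have not proved that its cumulants converge when $\beta\to\infty$. The bound along the flow, Eq. (19), requires a ferromagnetic regulator, although the results of Sec. V involve no regulator. Our argument does not cover competing interactions, and it does not exclude the supersymmetric theory as a formal field theory in $d=4$. Finally, the dimensional-reduction exponents satisfy Eq. (28) in $d=5$, so this case is not decided.

## APPENDIX A: OTHER SPIN VARIABLES AND NONZERO TEMPERATURE

Section IV A uses only that the matrix $A$ has nonpositive off-diagonal entries and nonnegative row sums. It therefore applies to any interaction $\frac14\sum_{x,y}c_{xy}(\varphi_x-\varphi_y)^2$ with $c_{xy}\ge0$.

For Ising spins, the proof of $D\ge0$ is unchanged and one can take $K=2$.

For an even polynomial $U_B$ of degree at least four with positive leading coefficient, $U_B''\ge1$ outside a bounded interval. Hence there is a constant $c_0\ge0$ such that $U_B'(\varphi+D)-U_B'(\varphi)\ge D-c_0$ for all $\varphi$ and all $D\ge0$. Equation (17) then gives Eq. (16) with $K=1+c_0$.

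At temperature $T>0$, replace Eq. (4) by

$$w[g]=T\log\int d\varphi\;e^{(g\cdot\varphi-S[\varphi])/T},$$

with a sum for Ising spins. This function is convex. Its gradient is the thermal average $\langle\varphi\rangle_g$, which replaces $\varphi[g]$ everywhere.

The Gibbs measure is ferromagnetic, so the FKG inequality applies: increasing functions have nonnegative covariance [23]. Going from $g$ to $g+f$ multiplies the measure by the increasing function $e^{f\cdot\varphi/T}$. This proves $D\ge0$, which is all that is needed for Ising spins.

For continuous spins, consider the law of $\varphi-K$ at source $g+f$. Relative to the law of $\varphi$ at source $g$, it has a density proportional to $e^{F/T}$, where $F=f\cdot\varphi-S[\varphi+K]+S[\varphi]$. By the choice of $K$,

$$\frac{\partial F}{\partial\varphi_x}=f_x-K\sum_yA_{xy}-U_B'(\varphi_x+K)+U_B'(\varphi_x)\le0.\tag{A1}$$

The FKG inequality gives $\langle\varphi_x\rangle_{g+f}-K\le\langle\varphi_x\rangle_g$, which is the upper bound in Eq. (16).

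## APPENDIX B: GENERAL DISTRIBUTIONS OF THE RANDOM FIELD

Let the $h_x$ be independent with a symmetric law $\mu$ such that $\int e^{s_0|h|}d\mu<\infty$ for some $s_0>0$. For $0\le s<s_0$, let $E_s$ be the average with the biased law $d\mu_s\propto e^{sh}d\mu$ at each site. This law increases stochastically with $s$.

Ground states may now be degenerate. We let $\varphi[g]$ be any measurable choice of ground state, or of an average of ground states. It is always a subgradient of $w$. Define $m_L(j,\sigma)=N^{-1}\sum_xE_\sigma\,\varphi_x[h+j]$.

*For $0<j\le1$ and $0<\sigma<s_0$, the unbiased model satisfies*

$$Q_L(B)\le2\,m_L(j,\sigma)^2+\frac{2K\,m_L(j,\sigma)}{|B|\,j\sigma}.\tag{B1}$$

Take $b$ and $M$ as in Sec. IV C, and let $Y(h)=w[h+b]-w[h]$ and $y(s)=E_sY$. The function $Y$ is locally Lipschitz, and by Eq. (16) its partial derivatives lie in $[0,K]$ almost everywhere. It is therefore nondecreasing and $K$-Lipschitz in each variable everywhere.

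Convexity gives $jM\le Y(h)$. Since $w$ is even, it also gives $-jM\le Y(-h)$. Adding these and averaging shows that $y(0)\ge0$. They also imply

$$j^2E_0M^2\le2E_0Y_+^2\le2E_sY_+^2\le2E_sY^2,\tag{B2}$$

where the second step uses that $Y_+^2$ is nondecreasing.

By monotonicity and convexity, $Y(h)\le Y(h+j-b)\le b\cdot\varphi[h+j]$. The value of $y$ does not change when $B$ is translated. Averaging over translations thus gives $0\le y(s)\le y(\sigma)\le j|B|\,m_L(j,\sigma)$ for $0\le s\le\sigma$.

Let $h^{(x)}$ be obtained from $h$ by replacing $h_x$ with an independent copy $h_x'$. The Efron–Stein inequality [20], followed by the monotonicity and Lipschitz property of $Y$, gives

$$\begin{aligned}\mathrm{Var}_sY&\le\frac12\sum_xE_s\big[(Y(h)-Y(h^{(x)}))^2\big]\\&\le\frac K2\sum_xE_s\big[(h_x-h_x')(Y(h)-Y(h^{(x)}))\big]\\&=K\sum_x\mathrm{Cov}_s(h_x,Y)=K\,y'(s).\end{aligned}\tag{B3}$$

Inserting Eq. (B3) in Eq. (B2) and averaging over $s\in[0,\sigma]$ proves Eq. (B1). With $j=\sigma=J$, the argument of Sec. V A then gives Eq. (28), where $\delta$ is defined from $m(J,J)$.

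For a Gaussian law, the bias $\sigma$ is a shift of the mean by $\Delta_B\sigma$. The choice $j=\Delta_B\sigma=J/2$ then reproduces Eq. (22).

## REFERENCES

[1] Y. Imry and S.-k. Ma, Phys. Rev. Lett. **35**, 1399 (1975).

[2] G. Grinstein, Phys. Rev. Lett. **37**, 944 (1976); A. Aharony, Y. Imry, and S.-k. Ma, *ibid.* **37**, 1364 (1976); A. P. Young, J. Phys. C **10**, L257 (1977).

[3] G. Parisi and N. Sourlas, Phys. Rev. Lett. **43**, 744 (1979).

[4] J. Z. Imbrie, Phys. Rev. Lett. **53**, 1747 (1984); J. Bricmont and A. Kupiainen, *ibid.* **59**, 1829 (1987).

[5] N. G. Fytas, V. Martín-Mayor, M. Picco, and N. Sourlas, Phys. Rev. Lett. **116**, 227201 (2016).

[6] N. G. Fytas, V. Martín-Mayor, M. Picco, and N. Sourlas, Phys. Rev. E **95**, 042117 (2017).

[7] M. Tissier and G. Tarjus, Phys. Rev. B **85**, 104202 (2012), arXiv:1110.5495.

[8] M. Tissier and G. Tarjus, Phys. Rev. B **85**, 104203 (2012).

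[9] G. Tarjus, M. Tissier, and I. Balog, SciPost Phys. **19**, 001 (2025).

[10] A. Kaviraj, S. Rychkov, and E. Trevisani, J. High Energy Phys. 03 (2021) 219, and arXiv:2112.06942; S. Rychkov, arXiv:2303.09654.

[11] M. Schwartz and A. Soffer, Phys. Rev. Lett. **55**, 2499 (1985). For multipoint extensions, see C. Itoi and Y. Sakamoto, arXiv:2003.03902.

[12] J. Villain, J. Phys. (France) **46**, 1843 (1985); A. J. Bray and M. A. Moore, J. Phys. C **18**, L927 (1985); D. S. Fisher, Phys. Rev. Lett. **56**, 416 (1986). The bounds (1) are collected and tested in $d=4$ by A. A. Middleton, arXiv:cond-mat/0208182.

[13] M. J. Buckingham and J. D. Gunton, Phys. Rev. **178**, 848 (1969); M. E. Fisher, *ibid.* **180**, 594 (1969).

[14] M. Aizenman and J. Wehr, Commun. Math. Phys. **130**, 489 (1990); M. Aizenman and R. Peled, *ibid.* **372**, 865 (2019).

[15] S. Chatterjee, Commun. Math. Phys. **337**, 93 (2015).

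[16] L. Balents, J.-P. Bouchaud, and M. Mézard, J. Phys. I (France) **6**, 1007 (1996); P. Le Doussal, arXiv:cond-mat/0605490 and arXiv:0809.1192.

[17] See F. Camia, C. Garban, and C. M. Newman, arXiv:1205.6612, and references therein.

[18] V. P. Leonov and A. N. Shiryaev, Theory Probab. Appl. **4**, 319 (1959).

[19] D. M. Topkis, Oper. Res. **26**, 305 (1978).

[20] S. Boucheron, G. Lugosi, and P. Massart, *Concentration Inequalities* (Oxford University Press, 2013), Chap. 3.

[21] N. G. Fytas and V. Martín-Mayor, Phys. Rev. Lett. **110**, 227201 (2013).

[22] D. Bakry, I. Gentil, and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators* (Springer, 2014), Chap. 4; J.-B. Bardet, N. Gozlan, F. Malrieu, and P.-A. Zitt, Bernoulli **24**, 333 (2018).

[23] C. M. Fortuin, P. W. Kasteleyn, and J. Ginibre, Commun. Math. Phys. **22**, 89 (1971); C. J. Preston, *ibid.* **36**, 233 (1974).
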